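# A ccc forcing that adds neither Cohen nor random reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prikry asked whether it is consistent that every nontrivial ccc forcing adds a Cohen real or a random real. Shelah asked whether this holds for Souslin ccc forcings. We answer both questions negatively in ZFC: Talagrand's Maharam algebra adds no random real. We also construct continuum many Souslin ccc forcings, none adding a Cohen or a random real, no two of which have a nontrivial subforcing in common. Hence every basis for the nontrivial ccc forcings has size at least $2^{\aleph_0}$.

## 1. Introduction

A forcing is *nontrivial* if every condition has two incompatible extensions. Prikry asked (see [V]) whether the following statement is consistent with ZFC.

> **(P)** Every nontrivial ccc forcing adds a Cohen real or a random real.

Shelah [S2, §4] asked whether (P) holds for Souslin forcings, that is, forcings on the reals whose domain, order and incompatibility relation are analytic.

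### Previous results

The earlier counterexamples to (P) use extra hypotheses, such as CH, a Souslin tree or a nowhere dense ultrafilter. Several consequences and special cases of (P) are known to be true or consistent.

- Shelah [S1] proved that a Souslin ccc forcing which adds an unbounded real adds a Cohen real.
- Błaszczyk and Shelah [BS] proved that (P) holds for σ-centered forcings if and only if there is no nowhere dense ultrafilter.
- Shelah [S3] proved that consistently no nontrivial ccc forcing has the Laver property. Veličković independently obtained this for the Sacks property (see [S3]).
- Under the P-ideal dichotomy, every ccc weakly distributive complete Boolean algebra is a Maharam algebra [BJP, V], and adds a splitting real if it is atomless [V]. In ZFC, a Souslin ccc forcing that adds no Cohen real has a Maharam algebra as its completion ([V]; see also [FZ]).
- Farah and Veličković [FV] proved that the product of two atomless Maharam algebras adds a Cohen real.

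Talagrand [T] constructed a Maharam algebra that is not a measure algebra. Perović and Veličković [PV] constructed uncountably many nonisomorphic separable ones. These results do not decide (P), because an algebra that carries no measure may still have an atomless measure algebra as a complete subalgebra.

### New results

Let $e$ be a nonzero element of a complete Boolean algebra $\mathbb B$. A *subalgebra below $e$* is a complete subalgebra of $\mathbb B{\restriction}e=\{b:b\le e\}$; its unit is $e$. Two complete algebras are *totally incomparable* if no atomless subalgebra below an element of the first is isomorphic to a subalgebra below an element of the second.

All our results are theorems of ZFC.

**Theorem A.** *Let $\mathbb B$ be Talagrand's algebra and $\nu$ its submeasure. If $\mathbb S$ is an atomless subalgebra below $e\ne0$, then for every $N$ there are $N$ pairwise disjoint elements of $\mathbb S$, each of submeasure at least $\min(1,\nu(e))/20$. Consequently $\mathbb B$ is a nontrivial Souslin ccc forcing that adds no Cohen real and no random real, below any condition.*

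Thus (P) is false, even for Souslin forcings. The next two results show that it cannot be repaired by adding a few forcings to the list.

**Theorem B.** *For each infinite $Z\subseteq\omega$ there is a separable atomless Maharam algebra $\mathbb B_Z$ satisfying the conclusions of Theorem A. If $Z\triangle Z'$ is infinite, then $\mathbb B_Z$ and $\mathbb B_{Z'}$ are totally incomparable.*

**Corollary C.** *For every family of fewer than $2^{\aleph_0}$ nontrivial ccc forcings, there is a nontrivial Souslin ccc forcing that adds no generic filter for any member of the family.*

The bound is optimal, since there are only $2^{\aleph_0}$ Souslin forcings.

The proof of Theorem A has two steps. First, the Borsuk–Ulam theorem gives, inside any atomless subalgebra, a splitting into two parts that are both large relative to every cylinder of a given length. Second, a localization property of Talagrand's submeasure shows that a long sequence of such splittings violates the law of large numbers: every pattern is approximately realized on a large set.

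Theorem A uses Talagrand's theorem that his submeasure is nonzero and exhaustive. Theorem B, which by itself answers both questions, does not use that theorem. Its algebras come from a shortened variant of the Roberts–Farah–Talagrand construction [R, Fa, T], for which we give full proofs.

## 2. Preliminaries

### Submeasures

A *submeasure* on a Boolean algebra is a finite, monotone, subadditive function $\nu$ with $\nu(0)=0$. It is *exhaustive* if $\nu(a_n)\to0$ for every disjoint sequence $(a_n)$.

A *Maharam submeasure* on a complete algebra is a strictly positive submeasure such that $a_n\downarrow0$ implies $\nu(a_n)\to0$. It is exhaustive, countably subadditive and continuous along monotone sequences. A complete algebra that carries one is a *Maharam algebra*. Below, distance and continuity refer to $d(a,b)=\nu(a\triangle b)$.

We use three standard facts.

**(F1)** If $\nu$ is exhaustive, the metric completion for $d$ is a complete Boolean algebra $\mathbb B_\nu$, and $\nu$ extends continuously to a Maharam submeasure on it. Maharam algebras are ccc and $\omega^\omega$-bounding, so they add no Cohen real. See [Fr, §393] and [T, §7].

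**(F2)** If $\nu,\rho$ are Maharam submeasures on the same algebra and $\rho(a_n)\to0$, then $\nu(a_n)\to0$. Otherwise a subsequence has $\rho(a_n)\le2^{-n}$ and $\nu(a_n)\ge\varepsilon$. Its limit superior $a$ then has $\rho(a)=0$ and $\nu(a)\ge\varepsilon$.

**(F3)** If each of the $R$ arguments of a Boolean polynomial is moved by distance at most $\delta$, its value moves by at most $R\delta$.

### Product spaces

Let $T=\prod_{i\in\omega}T_i$, where each $T_i$ is finite with at least two elements. Let $\Sigma_n=\prod_{i<n}T_i$. Let $\mathcal B=\mathcal B_\infty$ be the algebra of clopen sets, and let $\mathcal B_n$ consist of the sets that depend only on coordinates below $n$. For $X\in\mathcal B$ and $n\le\infty$, let $\langle X\rangle_n$ be the smallest member of $\mathcal B_n$ containing $X$.

For $s\in\Sigma_m$, let $[s]$ be its cylinder, and let $\pi_s:T\to[s]$ overwrite the first $m$ coordinates with $s$. The *section* of $X$ at $s$ is
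$$X/s=\pi_s^{-1}(X).$$
The map $X\mapsto X/s$ is a Boolean homomorphism. If $|s|\le|t|$, let $s*t$ be $t$ with its first $|s|$ entries overwritten by $s$. Then
$$(X/s)/t=X/(s*t).\tag{1}$$
For $|t|<v<\infty$ put
$$\operatorname{hole}(X,t,v)=T\setminus(\langle X\rangle_v/t).$$
We have $\langle Y/s\rangle_v=\langle Y\rangle_v/s$ whenever $|s|\le v$. Hence
$$\operatorname{hole}(\langle X\rangle_n/s,\;t,\;v)=\operatorname{hole}(X,\;s*t,\;v)\qquad\text{if }|s|\le|t|<v\le n.\tag{2}$$

**Lemma 1.** *Partition $\omega$ into finitely many intervals. For each interval $J=[m,n)$ of the partition, let $G_J\in\mathcal B_n$ satisfy $G_J/s\neq\emptyset$ for all $s\in\Sigma_m$. Then $\bigcap_JG_J\ne\emptyset$.*

*Proof.* Build a point one interval at a time. Given its initial part $s\in\Sigma_m$, choose $y\in[s]\cap G_J$ and continue from $y{\restriction}n$. Every extension of $y{\restriction}n$ lies in $G_J$. ∎

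A submeasure $\nu$ on $\mathcal B$ is *invariant* if it is preserved by all maps $(x_i)\mapsto(g_i(x_i))$, where $g_i$ is a permutation of $T_i$. For $s\in\Sigma_m$, the set $X/s$ is a union of $|\Sigma_m|$ images of $X\cap[s]$ under such maps. So invariance gives
$$\nu(X/s)\le|\Sigma_m|\,\nu(X).\tag{3}$$

Suppose that $\nu$ is nonzero, invariant and exhaustive. By (3), $X\mapsto\nu(X/s)$ extends to a continuous submeasure on $\mathbb B_\nu$. We write its value at $b$ as $\nu(b/s)$. Note that $\nu(1/s)=\nu(T)$.

Cylinders of equal length have equal submeasure, and there is a disjoint sequence of cylinders of lengths $1,2,3,\dots$. So the unit splits into finitely many arbitrarily small parts, and $\mathbb B_\nu$ is atomless. Its nonzero elements form a Polish space on which order and incompatibility are closed relations. Thus $\mathbb B_\nu$ is a nontrivial Souslin ccc forcing, and it adds no Cohen real.

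## 3. Simultaneous halving

The following lemma adapts the Borsuk–Ulam proof of the Hobby–Rice theorem [HR]. As in consensus halving [SS], the functions need not be additive.

**Lemma 2.** *Let $\mathbb S$ be an atomless Maharam algebra with unit $e$, and let $f_1,\dots,f_q:\mathbb S\to\mathbb R$ be continuous. There is $a\in\mathbb S$ with $f_i(a)=f_i(e\setminus a)$ for all $i$.*

*Proof.* For each $\varepsilon>0$, the elements of submeasure less than $\varepsilon$ are order dense, by atomlessness and exhaustivity. Take a maximal antichain of them. It is countable, and merging a tail gives a finite partition of $e$ into parts of submeasure less than $\varepsilon$. Hence there are finite partitions $P_n$ of $e$, each refining the previous one, whose parts have submeasure less than $2^{-n}$.

Assign to the parts of each $P_n$ nondegenerate closed intervals tiling $[0,1]$, compatibly with refinement. For an endpoint $t$, let $c(t)$ be the join of the parts to the left of $t$. For other $t$, let $c(t)$ be the join of the $c(t')$ over endpoints $t'\le t$. Then $c$ is increasing, $c(0)=0$ and $c(1)=e$. The oscillation of $c$ on each interval of stage $n$ is less than $2^{-n}$, so $c$ is continuous.

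For $x=(x_0,\dots,x_q)$ in the sphere $S^q$, put $t_j=\sum_{i<j}x_i^2$ and
$$a(x)=\bigvee_{j:\,x_j>0}\big(c(t_{j+1})\setminus c(t_j)\big).$$
The $j$th difference is $0$ when $x_j=0$. So $x\mapsto a(x)$ is continuous and $a(-x)=e\setminus a(x)$. Apply the Borsuk–Ulam theorem to the map $x\mapsto(f_i(a(x)))_{i\le q}$ from $S^q$ to $\mathbb R^q$. ∎

We use the lemma as follows. Let $\mathbb S$ be an atomless subalgebra below $e$ in a Maharam algebra $\mathbb B$. For $a\in\mathbb S$ write
$$\hat a=a\vee\neg e .$$
If $\lambda$ is a submeasure on $\mathbb B$, then, because $\hat a\vee\widehat{e\setminus a}=1$,
$$\lambda(\hat a)=\lambda(\widehat{e\setminus a})\quad\Longrightarrow\quad\text{both values are at least }\lambda(1)/2.\tag{4}$$

## 4. Localization excludes random reals

A family of *weighted sets* $(X,w)$, with $X\in\mathcal B$ and $w>0$, *generates* $\nu$ if $\nu(B)$ is the infimum of the total weights of the finite subfamilies covering $B$.

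**Definition.** A submeasure $\nu$ on $\mathcal B$ has *property (L)* if it is generated by a family that satisfies the following condition. Whenever $(X,w)$ is in the family, $w\le1$, and $\omega$ is partitioned into at most $4/w$ intervals, one of these intervals $J$ satisfies
$$\nu(\langle X\rangle_n/s)\le2w\qquad\text{for every interval }[m,n)\supseteq J\text{ and every }s\in\Sigma_m.\tag{5}$$

**Lemma 3.** *Let $\nu$ have property (L). Let $0<\gamma\le1$, $R\ge1$, $0<m_0<\dots<m_R$ and $C_i\in\mathcal B_{m_i}$. Suppose that $\nu(C_0)>2\gamma$ and*
$$\nu(C_i/s)>2\gamma\qquad(1\le i\le R,\ s\in\Sigma_{m_{i-1}}).$$
*Let $D$ be the set of points of $C_0$ that lie in all but at most $2\gamma R$ of $C_1,\dots,C_R$. Then $\nu(D)\ge\gamma$.*

*Proof.* Let $F$ be a finite subfamily of the generating family, of total weight less than $\gamma$. We find a point of $D$ that $F$ does not cover. Put $J_0=[0,m_0)$ and $J_{R+1}=[m_R,\infty)$. For $1\le i\le R$, call $J_i=[m_{i-1},m_i)$ a *block*.

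For each $(X,w)\in F$, group the $R$ blocks into at most $\lceil1/w\rceil$ runs, each of at most $\lceil wR\rceil$ consecutive blocks. Together with $J_0$ and $J_{R+1}$, the runs partition $\omega$ into at most $4/w$ intervals. Assign to $(X,w)$ one of these intervals satisfying (5).

Call a block *bad* if it lies in an assigned run of two or more blocks, and *good* otherwise. If such a run is assigned to $(X,w)$, then $wR>1$, so the run has at most $2wR$ blocks. Hence at most $2\gamma R$ blocks are bad.

In the partition $J_0,\dots,J_{R+1}$, merge each maximal string of consecutive bad blocks into one interval. Every assigned interval lies inside one interval of this new partition. For an interval $K=[m,n)$ of the new partition, let $U_K$ be the union of the sets $\langle X\rangle_n$ over the members of $F$ whose assigned interval lies in $K$. By (5),
$$\nu(U_K/s)<2\gamma\qquad(s\in\Sigma_m).$$
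If $K=J_i$, where $i=0$ or $J_i$ is good, put $G_K=C_i\setminus U_K$. Otherwise put $G_K=T\setminus U_K$. By the hypotheses, and since $\nu(T)>2\gamma$, each $G_K/s$ is nonempty. Lemma 1 gives a point in all the $G_K$. This point is in $D$ and is not covered by $F$. ∎

**Theorem 4.** *If $\nu$ is a nonzero, invariant, exhaustive submeasure on $\mathcal B$ with property (L), then $\mathbb B_\nu$ satisfies the conclusions of Theorem A.*

*Proof.* Let $\mathbb S$ be an atomless subalgebra below $e\neq0$, and fix $N\ge1$. Put
$$\gamma=\frac{\min(1,\nu(e))}{10},\qquad R=2^N,\qquad\delta=\frac{\gamma}{2(R+1)}.$$
Choose $m_0>0$ and $C_0\in\mathcal B_{m_0}$ within $\delta$ of $e$. Then $\nu(C_0)>2\gamma$.

Suppose that $m_{i-1}$ has been chosen, where $1\le i\le R$. Apply Lemma 2 to the finitely many functions $a\mapsto\nu(\hat a/s)$, $s\in\Sigma_{m_{i-1}}$. By (4), we get a partition of $e$ into $a_i^0,a_i^1\in\mathbb S$ with
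$$\nu(\hat a_i^{\,\eta}/s)\ge\nu(T)/2\ge5\gamma\qquad(\eta\in\{0,1\},\ s\in\Sigma_{m_{i-1}}).$$
By continuity there are clopen sets $C_i^\eta$ within $\delta$ of $\hat a_i^{\,\eta}$ such that $\nu(C_i^\eta/s)>2\gamma$ for all these $s$. Choose $m_i>m_{i-1}$ with $C_i^0,C_i^1\in\mathcal B_{m_i}$.

Let $A$ range over the subsets of $\{1,\dots,R\}$ of size at least $4R/5$. For a word $\sigma\in\{0,1\}^R$ put
$$b_\sigma=\bigvee_A\bigwedge_{i\in A}a_i^{\sigma(i)}=e\wedge\bigvee_A\bigwedge_{i\in A}\hat a_i^{\,\sigma(i)},\qquad D_\sigma=C_0\cap\bigcup_A\bigcap_{i\in A}C_i^{\sigma(i)}.$$
Then $b_\sigma\in\mathbb S$. Since $2\gamma\le1/5$, Lemma 3 gives $\nu(D_\sigma)\ge\gamma$. By (F3), $\nu(b_\sigma)\ge\gamma/2$.

If $\sigma$ and $\tau$ differ in more than $2R/5$ places, then $b_\sigma\wedge b_\tau=0$. Identify $\{1,\dots,R\}$ with $\{0,1\}^N$. The $N$ coordinate functions are then words, any two of which differ in $R/2$ places. They give $N$ disjoint elements of $\mathbb S$ of submeasure at least $\gamma/2$, as required.

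Now suppose that some $e\neq0$ forces that $\dot r$ is random over $V$. The map $B\mapsto e\wedge[\![\dot r\in B]\!]$ induces a complete homomorphism from the Lebesgue measure algebra to $\mathbb B_\nu{\restriction}e$. Its kernel is principal. Its range $\mathbb S$ is therefore an atomless subalgebra below $e$ that carries a strictly positive countably additive probability $\mu$.

By the first part, for every $N$ there is $b_N\in\mathbb S$ with $\mu(b_N)\le1/N$ and $\nu(b_N)\ge\min(1,\nu(e))/20$. This contradicts (F2). The remaining assertions were proved in Section 2. ∎

### Proof of Theorem A

We recall Talagrand's definition [T, §§3–4], numbering the coordinates from $0$. Let $|T_i|=2^{i+1}$ and $\alpha(k)=(k+5)^{-3}$. Let $N(k)$ and $M(k)$, for $k\ge1$, be his rapidly increasing sequences.

The class $\mathcal D$ consists of the sets
$$X=\{x:x_i\ne\tau_i\text{ for all }i\in I\},\quad\text{with weight }2^{-k}(N(k)/|I|)^{\alpha(k)},$$
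where $k\ge1$, $1\le|I|\le N(k)$ and $\tau_i\in T_i$.

For each $p$, let $\varphi_{p,p}$ be generated by $\mathcal D$, and continue by downward recursion on $k<p$. The class $\mathcal E_{k,p}$ consists of the triples $(X,I,w)$ such that:

- $X$ is clopen, and $I$ is a set of positive integers with $1\le|I|\le M(k)$;
- $w=2^{-k}(M(k)/|I|)^{\alpha(k)}$;
- $\varphi_{k+1,p}(\operatorname{hole}(X,t,v))\ge1$ for all $u<v$ in $I$ and all $t\in\Sigma_u$.

The submeasure $\varphi_{k,p}$ is generated by $\mathcal D\cup\bigcup_{k\le l<p}\mathcal E_{l,p}$. Fix a nonprincipal ultrafilter $\mathcal U$, and let $\mathcal E_k$ consist of the triples that belong to $\mathcal E_{k,p}$ for $\mathcal U$-almost all $p$. Talagrand's submeasure $\nu$ is generated by $\mathcal D\cup\bigcup_k\mathcal E_k$. His theorem states that $\nu$ is nonzero and exhaustive, and his algebra is $\mathbb B_\nu$.

By downward induction, all these classes are preserved by coordinatewise permutations. So $\nu$ is invariant.

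To check (L), take a generating set $X$ with parameters $k,I$ and weight $w$. Since $w\ge2^{-k}$, a partition into at most $4/w$ intervals has an interval $J$ with $|I\cap J|\ge2^{-k-2}|I|$. Replacing $I$ by $I\cap J$ multiplies the weight by at most $2^{(k+2)\alpha(k)}\le2$. Let $[m,n)\supseteq J$ and $s\in\Sigma_m$.

If $X$ comes from $\mathcal D$, then $\langle X\rangle_n/s\subseteq\{x:x_i\neq\tau_i\text{ for all }i\in I\cap J\}$, which gives (5).

If $(X,I,w)\in\mathcal E_{k,p}$, then (2) shows that $(\langle X\rangle_n/s,\,I\cap J,\,w')\in\mathcal E_{k,p}$, where $w'\le2w$ does not depend on $p$. The same implication therefore holds for $\mathcal E_k$, which again gives (5).

So Theorem 4 applies. ∎

## 5. The algebras $\mathbb B_Z$

From now on $T=\{0,1\}^\omega$. In the construction below, sets with many holes and the selection of disjoint gaps come from Roberts [R]. Large holes and slowly varying weights come from Farah [Fa]. The hierarchy of levels comes from Talagrand [T], and the exhaustivity argument follows [Fa, T]. We need neither the class $\mathcal D$ nor an ultrafilter.

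Put
$$h_0=4,\qquad h_{k+1}=4^{h_k^2},\qquad\varepsilon_k=32\cdot2^{-h_k}.$$
Fix an infinite $Z\subseteq\omega$.

**Definition.** A *piece* is a triple $(X,I,k)$, where $X\in\mathcal B$, $k\in Z$, $I\subseteq\omega$ and $3\le|I|\le h_{k+1}$, that satisfies $(*)$ below. We call $k$ its *level*, the elements of $I$ its *markers*, and
$$w=32\,|I|^{-1/(2h_k)}$$
its *weight*. A *gap* of $I$ is an interval $[u,v)$ where $u<v$ are consecutive elements of $I$.

> $(*)$ For every gap $[u,v)$ of $I$ and every $t\in\Sigma_u$, the set $\operatorname{hole}(X,t,v)$ is not covered by any finite family of pieces that have levels greater than $k$, all markers in $[u,v]$, and total weight less than $1$.

The empty family is allowed in $(*)$. The definition is a recursion on $\max I-\min I$, which exceeds $v-u$ because $|I|\ge3$. Every piece of level $k$ satisfies
$$w\ge\varepsilon_k,\qquad\text{and}\qquad w<16\ \Longrightarrow\ |I|>4^{h_k}.\tag{6}$$

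For $k\in\omega$, let $\nu_k$ be generated by the pieces of level at least $k$ together with the weighted set $(T,8)$. Put $\nu=\nu_0$, so that $\nu\le\nu_k$. By induction on $\max I-\min I$, coordinatewise permutations take pieces to pieces. So each $\nu_k$ is invariant.

**Lemma 5.** *Let $(X,I,k)$ be a piece of weight $w$.*

*(a) Let $I'$ consist of at least three consecutive elements of $I$. If $|s|\le\min I'$ and $\max I'\le n\le\infty$, then $(\langle X\rangle_n/s,I',k)$ is a piece of weight $w\,(|I|/|I'|)^{1/(2h_k)}$.*

*(b) Suppose that $w<16$ and that $\omega$ is partitioned into $Q\le4^{h_k}/2$ intervals. Then one of them, $J$, has the following property. For all $[m,n)\supseteq J$ and $s\in\Sigma_m$, the triple $(\langle X\rangle_n/s,I\cap J,k)$ is a piece of weight at most $Q^{1/(2h_k)}w\le2w$.*

*Proof.* Part (a) follows from (2), since every gap of $I'$ is a gap of $I$. For (b), choose $J$ with $|I\cap J|\ge|I|/Q$. This number exceeds $2$ by (6), so (a) applies. ∎

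Since $4/w\le4/\varepsilon_k\le4^{h_k}/2$, part (b) shows that $\nu$ has property (L).

**Lemma 6.** *$\nu_k(T)=8$ for every $k$.*

*Proof.* Put $c_k=16\cdot2^{-2^{-k}}$, so that $8\le c_k<c_{k+1}<16$. Fix $p$. We show by downward induction on $k\le p$ that no finite family of pieces with levels in $[k,p)$ and total weight less than $c_k$ covers $T$. As $p$ is arbitrary, this proves the lemma. For $k=p$ the family is empty.

Let $F$ be such a family for some $k<p$, and let $r$ be the number of its members of level $k$. If $r=0$, the induction hypothesis applies, so assume $r\geq1$. By (6), $r<2^{h_k-1}$, and each member of level $k$ has more than $4^{h_k}>16r$ markers.

We can choose 16 gaps for each member of level $k$ so that all $16r$ chosen gaps are disjoint. Indeed, from any list of $L$ sets, each with more than $L$ elements, one can choose one gap per set so that the gaps are disjoint. Take a set whose second element $v$ is least, and choose its first gap. Delete the elements below $v$ from the other sets, each of which loses at most one element, and continue by induction. Apply this with each marker set listed 16 times.

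The chosen gaps and the intervals that remain partition $\omega$ into $Q\le32r+1\le4^{h_k}$ intervals. Use Lemma 5(b) to assign one of these intervals to each member of $F$ of level greater than $k$. Since $h_{k+1}\ge2^{k+1}h_k$, the restriction in that lemma multiplies weights by at most
$$Q^{1/(2h_{k+1})}\le2^{h_k/h_{k+1}}\le c_{k+1}/c_k .$$

For an interval $J=[m,n)$ of the partition, let $U_J$ be the union of the sets $\langle Y\rangle_n$ over the members $Y$ assigned to $J$. Let $W_J$ be the sum of their restricted weights. Then $\sum_JW_J<c_{k+1}<16$. For each $s\in\Sigma_m$, the set $U_J/s$ is a union of pieces with levels in $[k+1,p)$, markers in $J$, and total weight at most $W_J$.

For each member $X$ of level $k$, pick one of its 16 gaps $J=[m,n)$ with $W_J<1$, and put
$$G_J=T\setminus(\langle X\rangle_n\cup U_J).$$
By $(*)$, $G_J/s\ne\emptyset$ for all $s\in\Sigma_m$. For every other interval $J$ put $G_J=T\setminus U_J$. The corresponding sections are nonempty by the induction hypothesis. Lemma 1 gives a point not covered by $F$. ∎

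**Lemma 7.** *Let $k\in Z$, $M=h_{k+1}-1$ and $n_0<\dots<n_M$. For $1\le l\le M$, suppose that $H_l\in\mathcal B_{n_l}$ and that $\nu_{k+1}(H_l/s)\ge1$ for all $s\in\Sigma_{n_{l-1}}$. Then $\nu(T\setminus\bigcup_lH_l)\le\varepsilon_k$.*

*Proof.* Let $X=T\setminus\bigcup_lH_l$. For $s\in\Sigma_{n_{l-1}}$ we have $\operatorname{hole}(X,s,n_l)\supseteq H_l/s$. So $(X,\{n_0,\dots,n_M\},k)$ is a piece, and its weight is $\varepsilon_k$. ∎

**Lemma 8.** *Let $(E_i)$ be clopen sets with $\nu_k(E_0\cup\dots\cup E_n)<1$ for all $n$. For every $\delta>0$ there is a clopen set $C$ with $\nu_k(C)\le2$ and $\nu_k(E_i\setminus C)\le\delta$ for all $i$.*

*Proof.* Cover $E_0\cup\dots\cup E_n$ by a finite family $F_n$ of pieces of level at least $k$, of total weight less than $1$. For each member, with set $X$, marker set $I$ and weight $w$, choose a *median* $r\in I$. This means that $I\cap[0,r]$ and $I\cap[r,\infty)$ both have at least $|I|/2$ elements. By (6) and Lemma 5(a),
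$$\nu_k(\langle X\rangle_r)\le2w,\qquad\nu_k(X/s)\le2w\quad\text{if }|s|\le r.$$
Let $V_{n,r}\in\mathcal B_r$ be the union of the sets $\langle X\rangle_r$ over the members of $F_n$ with median $r$. Then $\sum_r\nu_k(V_{n,r})\le2$.

If $i\le n$ and $E_i\in\mathcal B_l$, then $E_i\subseteq\bigcup_{r<l}V_{n,r}$. Otherwise some cylinder $[s]\subseteq E_i$ of length $l$ is covered by the members of $F_n$ with median at least $l$. Their sections at $s$ cover $T$, so $\nu_k(T)\le2$, contrary to Lemma 6.

Each $\mathcal B_r$ is finite. So along a subsequence of the $n$, each $V_{n,r}$ is eventually equal to some $V_r$. Then $\sum_r\nu_k(V_r)\le2$, and each $E_i$ is covered by finitely many $V_r$. Choose $r_0$ with $\sum_{r>r_0}\nu_k(V_r)\le\delta$, and put $C=\bigcup_{r\le r_0}V_r$. ∎

**Lemma 9.** *$\nu$ is exhaustive.*

*Proof.* Let $(E_i)$ be a disjoint sequence of clopen sets, and fix $k\in Z$ and $\delta>0$. We claim that for every $m$ there is a clopen set $H$ with
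$$\nu_{k+1}(H/s)\ge1\quad(s\in\Sigma_m),\qquad\limsup_i\nu(E_i\cap H)\le\delta.$$
We define $H$ separately on each cylinder $[s]$, $s\in\Sigma_m$.

Suppose first that some finite union $U$ of the $E_i$ has $\nu_{k+1}(U/s)\ge1$. Put $H\cap[s]=U\cap[s]$. This set meets only finitely many $E_i$.

Otherwise, Lemma 8 gives a clopen $C$ with $\nu_{k+1}(C)\le2$ and $\nu_{k+1}((E_i/s)\setminus C)\le8^{-m}\delta$ for all $i$. Let $C'=\bigcap_{t\in\Sigma_m}C/t$. Then $C'\subseteq C$ and $C'/s=C'$. Put $H\cap[s]=[s]\setminus C'$. By Lemma 6, $\nu_{k+1}(H/s)\ge6$. Moreover,
$$E_i\cap H\cap[s]\ \subseteq\ (E_i/s)\setminus C'=\bigcup_{t\in\Sigma_m}\big((E_i/s)\setminus C\big)/t .$$
By (3), this set has submeasure at most $2^{-m}\delta$. Summing over $s$ proves the claim.

Apply the claim $M=h_{k+1}-1$ times in succession to obtain $n_0<\dots<n_M$ and sets $H_l$ as in Lemma 7. Then $\limsup_i\nu(E_i)\le\varepsilon_k+M\delta$. Let $\delta\to0$, and then let $k\to\infty$ in $Z$. ∎

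Define $\mathbb B_Z=\mathbb B_\nu$. We have shown that $\nu$ is nonzero, invariant and exhaustive, and that it has property (L). Theorem 4 now gives the first assertion of Theorem B.

## 6. Total incomparability

By (6), a cover of weight less than $\varepsilon_k$ contains no piece of level at most $k$. Hence $\nu(X)<\varepsilon_k$ implies $\nu_{k+1}(X)=\nu(X)$. By (3), the map $X\mapsto\nu_{k+1}(X/s)$ therefore extends to a continuous submeasure on $\mathbb B_Z$. It has value $8$ at the unit, and
$$|\nu_{k+1}(a/s)-\nu_{k+1}(b/s)|\le2^{|s|}\,\nu(a\triangle b)\qquad\text{if }\nu(a\triangle b)<\varepsilon_k.\tag{7}$$

Lemma 7 shows that certain intersections of $h_{j+1}-1$ sets are small when $j\in Z$. The next lemma shows that such intersections stay large for $\nu_{k+1}$ when $Z$ omits the levels $k+1,\dots,j$.

**Lemma 10.** *Suppose that $k<j$ and $Z\cap(k,j]=\emptyset$. Let $1\le R<h_{j+1}$ and $m_0<\dots<m_R$. For $1\le i\le R$, let $C_i\in\mathcal B_{m_i}$ satisfy $\nu_{k+1}(C_i/t)\ge3$ for all $t\in\Sigma_{m_{i-1}}$. Then*
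$$\nu_{k+1}\big((C_1\cap\dots\cap C_R)/s\big)\ge3/2\qquad(s\in\Sigma_{m_0}).$$

*Proof.* By (1), the sets $C_i/s$ satisfy the same hypotheses as the $C_i$. So it suffices to show that $\nu_{k+1}(\bigcap_iC_i)\ge3/2$.

Let $F$ be a finite family of pieces of level greater than $k$, of total weight less than $3/2$. All its levels are at least $j+1$. The points $m_i$ cut $\omega$ into at most $R+2\le4^{h_{j+1}}/2$ intervals. Assign an interval to each member of $F$ by Lemma 5(b).

For an interval $J=[m,n)$, let $U_J$ be the union of the sets $\langle X\rangle_n$ over the members assigned to $J$. Then $\nu_{k+1}(U_J/t)<3$ for all $t\in\Sigma_m$. Apply Lemma 1 with $G_J=C_i\setminus U_J$ for $J=[m_{i-1},m_i)$, and with $G_J=T\setminus U_J$ for the other intervals. This gives a point of $\bigcap_iC_i$ that is not covered by $F$. ∎

### Proof of Theorem B

By symmetry, assume that $Z'\setminus Z$ is infinite. We use primes for the submeasures defined from $Z'$.

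Suppose that $\mathbb S$ is an atomless subalgebra below $e\ne0$ in $\mathbb B_Z$, and that $\theta$ is an isomorphism from $\mathbb S$ onto a subalgebra below $e'$ in $\mathbb B_{Z'}$. Put $\rho(a)=\nu'(\theta a)$. By (F2), $\nu$ and $\rho$ define the same topology on $\mathbb S$. As before, $\hat a=a\vee\neg e$.

Fix $j\in Z'\setminus Z$ with $j>\min Z$, and let $k$ be the largest element of $Z$ below $j$.

**Claim.** *For every $m$ there is $b\in\mathbb S$ with $\rho(b)\le2\varepsilon_j$ and $\nu_{k+1}(\hat b/s)>1$ for all $s\in\Sigma_m$.*

*Proof of the claim.* Put $R=h_{j+1}-1$ and $m_0=m$. Choose $\delta>0$ with $R\delta<\min(\varepsilon_j,2^{-m-1})$. Given $m_{i-1}$, where $1\le i\le R$, apply Lemma 2 to all the functions
$$a\mapsto\nu_{k+1}(\hat a/t),\qquad a\mapsto\nu'_{j+1}\big((\theta a\vee\neg e')/t\big)\qquad(t\in\Sigma_{m_{i-1}}).$$
Note that $\theta(e\setminus a)\vee\neg e'=\neg\theta a$. So by (4) we obtain $a_i\in\mathbb S$ with
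$$\nu_{k+1}(\hat a_i/t)\ge4,\qquad\nu'_{j+1}\big((\neg\theta a_i)/t\big)\ge4\qquad(t\in\Sigma_{m_{i-1}}).$$
Choose a clopen $C_i$ within $\delta$ of $\hat a_i$ in $\mathbb B_Z$, and a clopen $C_i'$ within $\delta$ of $\neg\theta a_i$ in $\mathbb B_{Z'}$. Take them close enough that $\nu_{k+1}(C_i/t)\ge3$ and $\nu'_{j+1}(C'_i/t)\ge3$ for all these $t$. Choose $m_i>m_{i-1}$ with $C_i,C_i'\in\mathcal B_{m_i}$.

Let $b=a_1\wedge\dots\wedge a_R$. Since $j\in Z'$, Lemma 7 gives $\nu'(T\setminus\bigcup_iC_i')\le\varepsilon_j$. By (F3), $\rho(b)\le\varepsilon_j+R\delta\le2\varepsilon_j$.

On the other hand, $\hat b=\bigwedge_i\hat a_i$ is within $R\delta<\varepsilon_k$ of $\bigcap_iC_i$. Lemma 10 and (7) give
$$\nu_{k+1}(\hat b/s)\ge3/2-2^mR\delta>1\qquad(s\in\Sigma_m).$$
This proves the claim.

Now put $M=h_{k+1}-1$ and $n_0=0$. For $l=1,\dots,M$, apply the claim with $m=n_{l-1}$ to obtain $b_l$. Choose a clopen $H_l$ within $\varepsilon_k/M$ of $\hat b_l$ such that $\nu_{k+1}(H_l/s)\ge1$ for all $s\in\Sigma_{n_{l-1}}$. Then choose $n_l>n_{l-1}$ with $H_l\in\mathcal B_{n_l}$.

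Let $g_j=b_1\vee\dots\vee b_M\in\mathbb S$. Since $e\setminus g_j=\neg\bigvee_l\hat b_l$, Lemma 7 and (F3) give
$$\nu(e\setminus g_j)\le2\varepsilon_k.$$
Since $M<h_{k+1}\le h_j$, we also have
$$\rho(g_j)\le2M\varepsilon_j\le64\,h_j2^{-h_j}.$$

Let $j\to\infty$ in $Z'\setminus Z$. Then $k\to\infty$, because $Z$ is infinite, so $\nu(e\setminus g_j)\to0$. Also $\rho(g_j)\to0$, so $\nu(g_j)\to0$ by (F2). Hence $\nu(e)=0$, a contradiction. ∎

### Proof of Corollary C

Let $\mathcal A$ be an almost disjoint family of $2^{\aleph_0}$ infinite subsets of $\omega$. Let $\mathbb Q$ be the Boolean completion of a nontrivial ccc forcing.

Suppose that $Z\in\mathcal A$ and that some nonzero $e\in\mathbb B_Z$ forces that $\dot H$ is a $V$-generic filter on $\mathbb Q$. Then $q\mapsto e\wedge[\![q\in\dot H]\!]$ is a complete homomorphism. So there is $q_Z\neq0$ such that $\mathbb Q{\restriction}q_Z$ is isomorphic to a subalgebra below $e$.

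If $Z\ne Z'$ and $q_Z\wedge q_{Z'}\ne0$, the atomless algebra $\mathbb Q{\restriction}(q_Z\wedge q_{Z'})$ contradicts Theorem B. So the $q_Z$ form an antichain, and only countably many $Z\in\mathcal A$ arise in this way for a given $\mathbb Q$. A family of fewer than $2^{\aleph_0}$ forcings therefore accounts for fewer than $2^{\aleph_0}$ members of $\mathcal A$. For any remaining $Z$, the forcing $\mathbb B_Z$ is as required. ∎
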